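\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\p{\partial}
\def\conj{\overline}
\let\phi=\varphi
\newcommand{\Int}{\mathop{\mathrm{int}}\nolimits}
\newcommand{\tb}{\mathop{\mathrm{tb}}\nolimits}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{{\Alph{mainthm}}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exm}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Hulls and handles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which open four-manifolds are homeomorphic to Runge domains in $\C^2$. The answer is given by handle calculus alone and involves no contact or symplectic condition. As applications, every ribbon disc complement is topologically isotopic to a Runge domain, and $\C^2$ contains both contractible Runge domains not homeomorphic to $\R^4$ and Runge domains that are exotic $\R^4$'s.
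\end{abstract}

\maketitle

\section*{Introduction}

A domain $U\subset\C^n$ is called a {\it Runge domain\/} if it contains the polynomially convex hull of each of its compact subsets. Equivalently, $U$ is pseudoconvex and every holomorphic function on $U$ is a locally uniform limit of polynomials. This property restricts the topology of~$U$: it has the homotopy type of an $n$-dimensional complex, and its $n$-th homology vanishes for all coefficient groups~\cite{Se,AN}. For $n\ge 3$, Cieliebak and Eliashberg~\cite{CE2} proved the converse for compact smoothly bounded domains. Such a domain is isotopic to a polynomially convex one if it satisfies the homological condition and has a handle decomposition with indices at most~$n$.

In dimension two there are further obstructions. Mark and Tosun~\cite{MT} showed that a contractible, strictly pseudoconvex and polynomially convex compact domain in $\C^2$ is a ball. Nemirovski, Reppekus, and Shcherbina~\cite{NRS} removed strict pseudoconvexity from this result, and from the results of~\cite{NS} on rational convexity, assuming only that the boundary is of class~$C^1$.

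For pseudoconvexity alone, the special obstructions of dimension two disappear in the topological category. By a theorem of Gompf~\cite{G2,G4}, an open subset of $\C^2$ is topologically isotopic to a pseudoconvex one if and only if it is homeomorphic to the interior of a handlebody with indices at most~$2$. His method gives no information about hulls. Polynomial convexity requires a Stein structure on the {\it complement\/} of the domain as well, and Gompf's construction moves the handles violating the Stein framing condition into that complement.

The purpose of this paper is to prove the counterpart of Gompf's theorem for Runge domains. To state it, consider pairs $(H,L)$ consisting of a compact $4$-manifold $H$ and a framed link $L\subset\p H$, and the following three operations on them.
\begin{itemize}
\item[(B)] Attach a $1$-handle to $H$ and add to $L$ a framed circle meeting the belt sphere of this handle once.
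\item[(S)] Slide one component of $L$ over another.
\item[(A)] Attach a $2$-handle to $H$ along a component of $L$ and delete this component from~$L$.
\end{itemize}
Start with the pair $(B^4,\varnothing)$ and perform a finite or infinite sequence of these operations. The union of the resulting manifolds $H$ will be called an {\it admissible handlebody}. At every step, attaching $2$-handles along all of $L$ gives back the ball. A compact admissible handlebody thus comes with an embedding in $B^4\subset\C^2$.

\begin{mainthm}
\label{thmA}
An open $4$-manifold is homeomorphic to a Runge domain in $\C^2$ if and only if it is homeomorphic to the interior of an admissible handlebody.
\end{mainthm}

The necessity of the condition is a one-parameter form of the index bound for strictly plurisubharmonic functions, see Proposition~\ref{necessary}. The substance of the theorem is that nothing else is needed. For compact handlebodies we also control the embedding.

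\begin{mainthm}
\label{thmB}
The interior of every compact admissible handlebody in $\C^2$ is topologically isotopic to a Runge domain. This applies, in particular, to the exterior of any system of ribbon discs in the ball.
\end{mainthm}

For instance, $(S^3-K)\times\R$ is homeomorphic to a Runge domain for every knot~$K$, see Corollary~\ref{products}. Neither theorem is true in the smooth category, because there are compact admissible handlebodies whose interiors have no Stein structure at all (Example~\ref{not-Stein}).

The rigidity found in \cite{MT} and~\cite{NRS} fails for open domains in both possible ways.

\begin{mainthm}
\label{thmC}
There exist contractible Runge domains in $\C^2$ that are not homeomorphic to $\R^4$. There also exist Runge domains in $\C^2$ that are homeomorphic but not diffeomorphic to~$\R^4$.
\end{mainthm}

Pseudoconvex exotic $\R^4$'s in $\C^2$, without the Runge property, were constructed in~\cite{G3}.

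The proof of Theorem~\ref{thmA} follows the given sequence of operations by a Weinstein homotopy of the ball, which is converted into polynomially convex sets by a theorem from~\cite{CE1}. The obstacle is that a Legendrian handle slide cannot be made along a band with arbitrary twisting. In the first step, we lead each band over a new $1$-handle. A $2$-handle cancelling it with a suitable framing would correct the twisting, but it need not be a Weinstein handle.

In the second step, these $2$-handles are replaced with Casson handles, as in~\cite{G1,G2}. The new point is that this can be done by a Weinstein homotopy of the complement. Once the handles along $L$ have been attached, each of the offending circles has a dual sphere, and the Legendrian light bulb trick of \cite{G1,DG2} becomes available. Dual spheres are inherited by the next stage of the Casson handle, so the process can be continued indefinitely.

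Two natural questions are {\it not\/} answered here. We do not control the closures of our domains, so we do not decide which compact topological $4$-manifolds are polynomially convex in~$\C^2$. We also do not know whether the interior of a compact contractible manifold other than the ball can be homeomorphic to a Runge domain. Theorem~\ref{thmA} turns the latter into a question of handle calculus.

\subsection*{Conventions}
Manifolds are oriented and, unless stated otherwise, smooth. A `topological isotopy' is a path of topological embeddings, not necessarily ambient. The interior of a finite or infinite handlebody does not depend on whether collars are inserted between successive handles, and we use both descriptions. We write psh for `plurisubharmonic'. For Kirby calculus, including the dotted circle notation for $1$-handles, we refer to~\cite{GS}.

\section{Handle calculus}

\subsection{Presentations of cobordisms}
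\label{subsec-pres}
Let $M$ be a closed connected $3$-manifold. A {\it presentation\/} over $M$ is a pair $(N,L)$, where $N$ is obtained from $M\times[0,1]$ by attaching $1$-handles and $L$ is a framed link in its upper boundary $\p_+N$. It presents the cobordism $N\cup_L$ obtained by attaching $2$-handles along~$L$. Presentations are considered up to diffeomorphisms fixed on~$M$. If there are no $1$-handles, we write $(M,L)$.

A {\it stabilisation\/} adds a $1$-handle together with a circle meeting its belt sphere once. By moving and rotating one foot of the handle, we may assume that the new pair lies in a small ball and has any framing we like. Two presentations are {\it $2$-equivalent\/} if they are related by slides of $2$-handles, stabilisations, and their inverses. Concatenation of presentations is well defined up to $2$-equivalence.

A Morse function without critical points of index greater than $2$ on a connected cobordism from $M$ gives a presentation: order the critical points by index and let $N$ contain those of index $0$ and~$1$. If two functions are joined by a generic path with the same index bound, their presentations are $2$-equivalent. This is Cerf theory~\cite{Ce}, see~\cite[\S 4.2]{GS}. Note that slides of $1$-handles and cancellations of $0$-handles do not affect the pair~$(N,L)$.

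\begin{lem}
\label{moves}
If $(\p H,L)$ is $2$-equivalent to $(N,L'\sqcup L'')$, then finitely many operations {\rm (B)}, {\rm (S)}, {\rm (A)} lead from $(H,L)$ to $(H\cup N\cup_{L'},L'')$.
\end{lem}

\begin{proof}
To each intermediate presentation $(N_k,L_k)$ associate the pair $(H\cup N_k,L_k)$. Stabilisations and slides are then the operations (B) and~(S). The inverse of a stabilisation is the operation (A) applied to the cancelling circle. At the end, apply (A) to the components of~$L'$.
\end{proof}

\begin{exm}[Ribbon discs]
\label{ribbon}
Let $H$ be the exterior of a system of disjoint ribbon discs in $B^4$. It has a dotted circle for each minimum and a $2$-handle for each band. The attaching circle of the latter is a thin loop that follows the band and hooks the dotted circles at its two ends~\cite[\S 6.2]{GS}.

Choose one minimum on each disc and let $L$ consist of the $0$-framed meridians of the chosen dotted circles. Then $H\cup_L=B^4$. The handles along $L$ cancel the chosen dotted circles. A loop that has lost the dotted circle at one of its ends retracts to a meridian of the circle at the other end and cancels it in turn. The minima and bands of each disc form a tree, so all handles are eventually cancelled. By Lemma~\ref{moves}, $H$ is admissible, with its given embedding in the ball.
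\end{exm}

\subsection{Trading $1$-handles}
In an admissible handlebody, the complement of each finite stage consists of $2$-handles only. The next lemma shows that this is no real restriction.

\begin{lem}
\label{trading}
Let $(N,L)$ present a simply connected cobordism from~$M$. Then $(\p_+N,L)$ is $2$-equivalent to the concatenation of a set of $2$-handles cancelling the $1$-handles of $N$ with a copy of $(N,L)$.
\end{lem}

\begin{proof}
Let $x_1,\ldots,x_k$ be the $1$-handles of $N$ and $S_1,\ldots,S_k$ their belt spheres. Stabilise by adding $1$-handles $x_i'$ parallel to $x_i$ and circles $a_i$ running once over $x_i$ and back over~$x_i'$. Slide every strand of $L$ passing over $x_i$ over~$a_i$. This turns $L$ into a link $L'$ such that $L'$ and the handles $x_i'$ form a copy $(N',L')$ of $(N,L)$. Each $S_i$ now meets the whole link in a single point, which lies on~$a_i$.

The components of $L'$ normally generate $\pi_1(\p_+N')$. So we can slide $a_i$ over them, along bands missing the spheres, until it is homotopic to a circle avoiding all the~$x_j'$. The homotopy is fixed near $S_i$ and otherwise misses the spheres. Any crossing change involving $a_i$ can be achieved by an isotopy of the link, by pushing the other strand along $a_i$ and around~$S_i$. We may therefore assume that the $a_i$ avoid the handles~$x_j'$, while $L'$ is unchanged. The handles along the $a_i$ can now be attached first, and they cancel the~$x_i$.
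\end{proof}

\section{Weinstein cobordisms and polynomial convexity}

\subsection{Legendrian handle moves}
A four-dimensional Weinstein cobordism is described by its $1$-handles and a Legendrian link. The $2$-handles are attached with the {\it Weinstein framing\/} $\tb-1$. We write $C\sim C'$ if two Weinstein cobordisms are Weinstein homotopic after a diffeomorphism fixed on the lower boundary. The following standard facts will be used. For (W1) and (W2) see~\cite[Chapter~12]{CE1}, for (W3) see~\cite{DG1}, and for (W4) see~\cite[\S 3]{G1}.

\begin{itemize}
\item[(W1)] The class of a cobordism is unchanged if we reorder handles attached to a common level set, or move an attaching circle by a Legendrian isotopy in the boundary of the union of the handles preceding it.

\item[(W2)] A $1$-handle and a $2$-handle whose Legendrian attaching circle meets the belt sphere once form a trivial cobordism. If the pair is attached inside a Darboux ball, the level set is unchanged outside this ball.

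\item[(W3)] Given an arc joining two attaching circles $\Lambda_1$ and $\Lambda_2$, one can slide $\Lambda_1$ over $\Lambda_2$ by a Legendrian isotopy as in (W1). The slide may be prescribed to be an addition or a subtraction. It is made along a band whose core is $C^0$-close and isotopic to the given arc. The twisting of the band {\it cannot\/} be prescribed.

\item[(W4)] Let a Darboux ball meet a Legendrian knot in a standard arc. One can attach a $1$-handle in this ball and replace the arc with a Legendrian arc that runs over the handle twice, in opposite directions, and forms a positive clasp. This increases $\tb$ by $2$ and does not change the rotation number. It is the usual diagram of a positive double point in the core of a $2$-handle.
\end{itemize}

A Legendrian stabilisation $S_\pm$ decreases $\tb$ by $1$ and changes the rotation number by~$\pm1$. Our source of flexibility is the following form of the light bulb trick.

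\begin{lem}
\label{bulb}
Let $\tau$ be a Legendrian knot in a tight contact $3$-manifold that meets an embedded sphere $S$ transversally in one point. Let $\tau'$ be obtained by replacing the arcs of $\tau$ in finitely many small balls, disjoint from $S$, with arbitrary Legendrian arcs, so that the total rotation number is unchanged. Then $\tau'$ is Legendrian isotopic to $\tau$ in any neighbourhood of the union of $\tau$, $S$, and the balls.
\end{lem}

\begin{proof}
A regular neighbourhood of this union is a punctured $S^1\times S^2$. Make its boundary convex and fill it with a standard contact ball. The result is tight, and hence is the standard $S^1\times S^2$ by~\cite{El}.

Both knots meet $S$ once, so they are smoothly isotopic to $S^1\times\{\mathrm{pt}\}$. Legendrian knots in this class with equal rotation numbers are Legendrian isotopic~\cite{DG2,CDL}. (Swinging the strand around the sphere shows that such a knot is Legendrian isotopic to its stabilisation $S_+S_-$, and any two of them have a common stabilisation by~\cite{FT}.) A generic isotopy misses the centre of the added ball. Conjugating it by a contact contraction of the ball, we make it miss the whole ball.
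\end{proof}

\subsection{From Weinstein homotopies to Runge domains}
We need the Stein deformation theorem of Cieliebak and Eliashberg \cite[Theorem~1.1 and \S 15.1]{CE1}, which holds in all dimensions and without any flexibility assumption.

\begin{thm}
\label{CE}
Let a Weinstein homotopy on a compact complex cobordism start at the structure defined by a strictly psh function, and let $\phi$ be its final Lyapunov function. There is a diffeomorphism $h$, fixed on the boundary, such that $\phi\circ h^{-1}$ is strictly psh after an increasing reparametrisation. The Weinstein structure of this psh function is homotopic, with fixed function, to the image of the final structure under~$h$.
\end{thm}

\begin{prop}
\label{realisation}
Let $Z_0=\varnothing$ and let $C_0$ be the standard Weinstein ball. Suppose that Weinstein domains $Z_n$ and Weinstein cobordisms $C_n$, $D_n$ with lower boundary $\p Z_n$ satisfy
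$$
Z_{n+1}=Z_n\cup D_n\quad\text{and}\quad C_n\sim D_n\cup C_{n+1}\qquad\text{for all } n\ge 0.
$$
Then $\bigcup Z_n$ has an embedding $f$ onto a Runge domain in $\C^2$ such that every $f(Z_n)$ is strictly pseudoconvex and polynomially convex. Moreover, $f|_{Z_n}$ extends to a diffeomorphism of $Z_n\cup C_n$ onto the closed unit ball~$\conj B$.
\end{prop}

\begin{proof}
We construct diffeomorphisms $f_n:Z_n\cup C_n\to\conj B$ such that the Weinstein structure on $f_n(C_n)$ is homotopic to that of a strictly psh function on this cobordism. For $n=0$, take $|z|^2$.

Given $f_n$, continue the homotopy to $D_n\cup C_{n+1}$ and apply Theorem~\ref{CE} on $f_n(C_n)$. We get $f_{n+1}$, equal to $f_n$ on $Z_n$, and a strictly psh function on $f_n(C_n)$ having $f_{n+1}(\p Z_{n+1})$ as a regular level. Its restriction to $f_{n+1}(C_{n+1})$ has the property required for the next step. Extend this function to $f_n(Z_n)$ by its minimum value. The extension is psh on the ball, so its sublevel set $f_{n+1}(Z_{n+1})$ is polynomially convex, see~\cite[\S 1.1]{NRS}.

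The maps $f_n|_{Z_n}$ define~$f$. Every compact subset of the image lies in some $f(Z_n)$, and so does its hull.
\end{proof}

\section{Runge domains are admissible}

\begin{prop}
\label{necessary}
Every Runge domain $U\subset\C^2$ is diffeomorphic to the interior of an admissible handlebody.
\end{prop}

\begin{proof}
Exhaust $U$ by connected components $W_1\Subset W_2\Subset\cdots$ of regular sublevel sets of a strictly psh exhaustion function, and let $W_0\Subset W_1$ be a round ball. These domains are strictly pseudoconvex and polynomially convex, and their boundaries are connected. Let $C_j$ be the cobordism between $W_j$ and a large round ball, and let $D_j=W_{j+1}-\Int W_j$.

By polynomial convexity, each of these cobordisms carries a strictly psh function equal to $0$ on the lower boundary and to $1$ on the upper one, and regular on both. It is obtained by patching a psh function vanishing precisely on $W_j$ with defining functions of the two boundaries, cf.~\cite{CE2}. Such functions form a convex set, and their critical points have index at most~$2$. By \S\ref{subsec-pres}, the generic ones give presentations that are all $2$-equivalent. Functions on adjacent cobordisms can be glued after convex reparametrisations, and enlarging the ball only adds a collar. Hence
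\begin{equation}
\label{2eq}
C_j\ \text{ is $2$-equivalent to the concatenation of }\ D_j\ \text{ and }\ C_{j+1}.
\end{equation}

Choose a presentation $(N_j,L_j)$ of $C_j$, trivial for $j=0$, and set $H_j=W_j\cup N_j$. The cobordism $C_j$ is built from a $3$-sphere by attaching handles of index at least~$2$, so it is simply connected. By Lemma~\ref{trading} and~\eqref{2eq}, the presentation $(\p H_j,L_j)$ is $2$-equivalent to the concatenation of $2$-handles cancelling $N_j$, the cobordism $D_j$, and $(N_{j+1},L_{j+1})$.

By Lemma~\ref{moves}, finitely many operations lead from $(H_j,L_j)$ to $(H_{j+1},L_{j+1})$. The resulting inclusion factors as
$$
H_j\subset W_j\cup(\text{collar})\subset W_{j+1}\subset H_{j+1},
$$
and restricts to the given inclusion on~$W_j$. So $\bigcup H_j$ and $\bigcup W_j$ have diffeomorphic interiors.
\end{proof}

\section{Construction of Runge domains}

\subsection{Casson towers and Weinstein models}
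A {\it kinky handle\/} is a regular neighbourhood of a disc with transverse double points, attached along a framed circle. Its boundary contains standard framed circles, one for each double point, which we call its {\it tips}. Attaching $2$-handles along the tips turns it into an ordinary $2$-handle with the same framed attaching circle.

A {\it tower of height\/} $0$ is a framed circle, regarded as its own tip. A tower of height $m+1$ is obtained by attaching kinky handles to all tips of a tower of height~$m$. The union of an infinite sequence of such towers, with the boundary removed except for the open attaching region, is a {\it Casson handle}. Freedman's theorem~\cite{Fr} says that every Casson handle is homeomorphic to $D^2\times\R^2$, by a homeomorphism extending the identification of the attaching region with $S^1\times\R^2$ given by the framing.

\begin{df}
\label{model}
A {\it model\/} of a pair $(H,L)$ consists of a Weinstein domain $Z$ and a Legendrian link $\Lambda\sqcup T\subset\p Z$ with the following additional structure.
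\begin{itemize}
\item[(M1)] As a smooth manifold, $Z$ is obtained from a handlebody $Z^\circ$ by attaching finitely many disjoint finite towers. The link $T$ consists of their tips, and $\Lambda$ lies in $\p Z^\circ$ away from the towers. Replacing each tower with a $2$-handle turns $Z$ into $H$, and turns $\Lambda$ with its Weinstein framing into~$L$.

\item[(M2)] The framing of each $\tau\in T$ as a tip, which we call its {\it correct\/} framing, differs from its Weinstein framing by an even number.

\item[(M3)] The boundary of $Z\cup_\Lambda$ contains disjoint spheres $S_\tau$, $\tau\in T$, such that $S_\tau$ meets $\tau$ transversally once and misses the other tips.
\end{itemize}
The {\it complement\/} of the model is the Weinstein cobordism $C$ from $\p Z$ with attaching link $\Lambda\sqcup T$.
\end{df}

The tips have their Weinstein framings in $C$, and not the correct ones. It is this discrepancy that allows $Z\cup C$ to be the standard Weinstein ball for an arbitrary admissible~$H$.

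A model $Z'$ of $(H',L')$, with complement $C'$, {\it extends\/} a model $Z$ of $(H,L)$ if
$$
Z'=Z\cup D\quad\text{and}\quad C\sim D\cup C'
$$
for a Weinstein cobordism $D$ of the following kind. It consists of handles attached to $Z^\circ$ away from the towers and of kinky handles attached to tips, and after the replacement in (M1) it induces the inclusion $H\subset H'$.

\subsection{Following the three operations}

\begin{prop}
\label{follow}
If $(H',L')$ is obtained from $(H,L)$ by one of the operations {\rm (B)}, {\rm (S)}, {\rm (A)}, then every model of $(H,L)$ extends to a model of $(H',L')$.
\end{prop}

\begin{proof}
(B) Choose a Darboux ball in $\p Z^\circ$ disjoint from $\Lambda$, the towers, and the spheres~$S_\tau$. Create a cancelling pair in it by (W2). Add the $1$-handle to $Z^\circ$ and the circle to~$\Lambda$. By \S\ref{subsec-pres}, this represents the given operation. The boundary of $Z\cup_\Lambda$ is unchanged outside the ball, so (M3) persists.

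\smallskip
\noindent
(A) Attach the Weinstein handle along the corresponding component of $\Lambda$ to $Z^\circ$. It has the required framing by (M1). The manifold $Z\cup_\Lambda$ does not change.

\smallskip
\noindent
(S) Suppose that $\Lambda_1$ is to be slid over $\Lambda_2$ along a band $b\subset\p H$ with core~$\alpha$. By general position, $\alpha$ misses the belt circles of the $2$-handles that replace the towers. We may therefore push $b$ off these handles and regard it as a band in $\p Z^\circ$ away from the towers.

Choose a small Darboux ball meeting $\alpha$ in a subarc and disjoint from $\Lambda$, the towers, and the spheres. Create in it a cancelling pair consisting of a $1$-handle $y$ and a Legendrian circle~$t$. Reroute $\alpha$ so that it runs once over $y$ alongside~$t$. In Kirby's notation, $y$ is a dotted circle around $\alpha$ and $t$ is its meridian. Now use (W3) to slide $\Lambda_1$ over $\Lambda_2$ along the new arc, by addition or subtraction as prescribed by~$b$. Let $b'$ be the band of this slide and $\Lambda'$ the resulting Legendrian link.

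Give $t$ an arbitrary framing and cancel it smoothly against~$y$. Then $b'$ becomes a band with core~$\alpha$, which differs from $b$ by an integer number of full twists. Changing the framing of $t$ by one changes this integer by one. So there is a framing of $t$ for which we get exactly~$b$, and we declare it to be the correct one. If its parity differs from that of the Weinstein framing, we create the pair with $t$ stabilised once, in a small ball away from~$b'$. This is allowed by (W2) and does not affect the smooth picture.

Add $y$ to $Z^\circ$, and add $t$ to $T$ as a tower of height~$0$. Conditions (M1) and (M2) hold by construction, and the required Weinstein homotopy is given by (W2) and~(W3).

It remains to check (M3). Before the slide, the belt sphere of $y$ is disjoint from $\Lambda$ and from the old spheres and tips, and it meets $t$ once. So (M3) holds for $\Lambda$ and $T\sqcup t$. The slide is an isotopy of $\Lambda_1$ across the handle along $\Lambda_2$, and it is disjoint from $T\sqcup t$. It therefore induces a diffeomorphism
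$$
\p\bigl((Z\cup y)\cup_\Lambda\bigr)\longrightarrow\p\bigl((Z\cup y)\cup_{\Lambda'}\bigr)
$$
fixing $T\sqcup t$. The images of the spheres under this diffeomorphism are the new spheres.
\end{proof}

\subsection{Growing the towers}
The next proposition is the central step of the construction.

\begin{prop}
\label{grow}
Every model of $(H,L)$ extends to a model of the same pair, with the same $Z^\circ$, in which each tower is one stage higher.
\end{prop}

\begin{proof}
We treat the tips one at a time. Let $\tau\in T$.

\smallskip
\noindent
1) {\it The kinky handle.} By (M2), there are integers $m\ge 1$ and $l\ge 0$ such that the correct framing of $\tau$ is its Weinstein framing plus $2m-2l$. Choose small disjoint Darboux balls $\beta_1,\ldots,\beta_m$ along $\tau$, away from $\Lambda$, the spheres, and the other tips. Apply (W4) in each of them, attaching a $1$-handle $y_i$ in~$\beta_i$. Then apply $S_+S_-$ to the resulting knot $l$ times in one more small ball along~$\tau$. Denote the knot so obtained by~$\tau'$.

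The handles $y_i$ and the Weinstein $2$-handle along $\tau'$ form a kinky handle with $m$ positive double points, attached along $\tau$ with the {\it correct\/} framing. Let $Z'$ be the union of $Z$ with this kinky handle. Its tips are circles $t_i$ lying over $\beta_i$ and meeting the belt sphere of $y_i$ once. Make them Legendrian and stabilise once where necessary, so that (M2) holds. Replace $\tau$ in $T$ with $t_1,\ldots,t_m$. Condition (M1) is then clear.

\smallskip
\noindent
2) {\it The Weinstein homotopy.} We must show that the cobordism with the $1$-handles $y_i$ and the attaching link
\begin{equation}
\label{newlink}
\Lambda\sqcup\tau'\sqcup t_1\sqcup\cdots\sqcup t_m\sqcup(T-\tau)
\end{equation}
is equivalent to~$C$. By (W1), we may attach the handles along $\Lambda$ and the $t_i$ first. The pairs $(y_i,t_i)$ cancel by (W2), so the level set reached at this point is $M=\p(Z\cup_\Lambda)$. It is Weinstein fillable and hence tight.

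Seen in $M$, the knot $\tau'$ agrees with $\tau$ outside the chosen balls. Inside $\beta_i$ it is a knotted arc, because $t_i$ has been given its Weinstein framing. Since $\tau'$ runs over each $y_i$ algebraically zero times, its rotation number does not depend on how the contact structure is trivialised over these handles. It is therefore equal to that of~$\tau$.

Apply Lemma~\ref{bulb} with the sphere~$S_\tau$. It gives a Legendrian isotopy from $\tau'$ to $\tau$ in $M$, in the complement of the other tips. By (W1), the cobordism~\eqref{newlink} is equivalent to~$C$. On the other hand, attaching the $y_i$ and $\tau'$ first exhibits it as the union of the kinky handle and the complement of the new model.

\smallskip
\noindent
3) {\it The new spheres.} Work in the boundary of $(Z\cup y_1\cup\cdots\cup y_m)\cup_\Lambda$. The belt sphere of $y_i$ meets $t_i$ once and $\tau'$ twice, and misses all other tips and the old spheres. The sphere $S_\tau$ meets $\tau'$ once and misses all the tips of the new model.

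Remove the $2m$ intersections of the belt spheres with $\tau'$ by tubing each of them along $\tau'$ into its own parallel copy of~$S_\tau$. Using nested tubes, we obtain disjoint embedded spheres $S_{t_1},\ldots,S_{t_m}$ that miss $\tau'$ and have the same intersections with the tips as the belt spheres. They survive the attachment of the $2$-handle along $\tau'$. Together with the spheres of the remaining tips, they give~(M3).
\end{proof}

\subsection{Passing to the limit}

\begin{proof}[Proof of Theorem\/~{\rm\ref{thmA}}]
One implication is Proposition~\ref{necessary}. For the other, let $(H_j,L_j)$ be a sequence of pairs defining an admissible handlebody. The standard ball with empty links is a model of $(B^4,\varnothing)$ with trivial complement. Apply Propositions~\ref{follow} and~\ref{grow} alternately, and only the latter once the sequence has ended, if it is finite. This gives a sequence of models $Z_n$ with complements $C_n$, each extending the previous one. By Proposition~\ref{realisation}, the interior of $\bigcup Z_n$ is diffeomorphic to a Runge domain~$U$.

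Now regard the handlebodies as built without collars. Once a tower has appeared, no later handle of $Z_n^\circ$ is attached to it, and its height tends to infinity. Thus $U$ is obtained from $\bigcup\Int Z_n^\circ$ by adding disjoint Casson handles along open solid tori. By (M1), adding copies of $D^2\times\R^2$ along the same framed solid tori gives the interior of $\bigcup H_j$.

Map the second manifold to the first by the identity on $\bigcup\Int Z_n^\circ$ and by Freedman's homeomorphism on each open $2$-handle. Both manifolds are increasing unions of the open subsets formed by $\Int Z_n^\circ$ and the finitely many handles present at stage~$n$. Our map is a homeomorphism on each of these subsets, and hence a homeomorphism.
\end{proof}

\begin{proof}[Proof of Theorem\/~{\rm\ref{thmB}}]
Let $(H,L)$ be the last pair of a finite sequence, oriented by its embedding in $\C^2$. In the construction above, $Z^\circ$ and $\Lambda$ eventually stop changing. Let $g:\Int H\to U$ be the resulting homeomorphism.

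Shrinking $\Int H$ inside itself, we see that $g$ is isotopic to the restriction of a topological embedding $g'$ of~$H$. The image of $g'$ consists of $Z^\circ$ and a compact topological $2$-handle inside each Casson handle. By compactness, it lies in $Z_n$ for some~$n$.

The handles along $\Lambda$ are attached to $Z^\circ$ away from the towers, and they are part of~$C_n$. By the last assertion of Proposition~\ref{realisation}, $g'$ therefore extends to an orientation preserving topological embedding of $H\cup_L=B^4$ in $\C^2$. Every such embedding is isotopic to the inclusion, by Kister's theorem~\cite{Ki} and the four-dimensional stable homeomorphism theorem~\cite[\S 8.1]{FQ}. So $g$ is isotopic to the inclusion of $\Int H$. The statement on ribbon discs follows from Example~\ref{ribbon}.
\end{proof}

\begin{rem}
Using only Proposition~\ref{follow}, we obtain a statement about compact sets in the smooth category. Every compact admissible handlebody contains finitely many disjoint properly embedded discs whose exterior is diffeomorphic to a strictly pseudoconvex, polynomially convex domain in $\C^2$. The discs are the cocores of the $2$-handles along the tips.
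\end{rem}

\section{Applications to the topology of Runge domains}

\subsection{Products and a smooth obstruction}

\begin{cor}
\label{products}
Let $M\subset\R^3$ be a compact connected smoothly bounded domain. Then $\Int M\times\R$ is homeomorphic to a Runge domain in $\C^2$ if and only if $\p M$ is connected.
\end{cor}

\begin{proof}
If $\p M$ is disconnected, then $H_2(M;\Z)\ne0$, which is impossible for a Runge domain. If it is connected, Fox's reimbedding theorem~\cite{Fox} identifies $M$ with the exterior of a connected graph in $S^3$. After contracting a maximal tree, $M$ becomes the exterior of a system of arcs in $B^3$. The product of these arcs with an interval is a system of ribbon discs in $B^3\times[0,1]$, and Theorem~\ref{thmB} applies.
\end{proof}

\begin{exm}
\label{not-Stein}
Apply (B) twice, obtaining $1$-handles $x,y$ and circles $a,b$ representing $x$ and $y^{-1}$. Slide $b$ over $a$ three times so that it represents
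$$
x\cdot yxy^{-1}\cdot x^{-1}\cdot y^{-1},
$$
and apply (A) to it. The initial framing of $b$ is arbitrary. We thus get admissible handlebodies $H_k$, $k\in\Z$, which differ only in that the framing of their single $2$-handle is shifted by~$k$.

The fundamental group of $H_k$ is the trefoil group, with Alexander polynomial $t^2-t+1$. Since
$$
(t^2-t+1)(t^4+t^3-t-1)=t^6-1,
$$
four suitably oriented lifts of the $2$-handle to the six-fold cyclic cover form a cycle. Their attaching circles bound a connected embedded surface in the cover of the $1$-handlebody. Adding the cores, we get a closed surface $\Sigma$ in the cover of $H_k$ with $\Sigma\cdot\Sigma=s+4k$, where $s$ and the genus $g$ of $\Sigma$ do not depend on~$k$.

A finite cover of a Stein surface is Stein, and a homologically non-trivial surface in a Stein surface satisfies $\Sigma\cdot\Sigma\le 2g-2$, see~\cite{LM}. For large $k$, the interior of the admissible handlebody $H_k\,\natural\,H_{-k}$ therefore has no Stein structure with either orientation. Nevertheless, it is topologically isotopic to a Runge domain.
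\end{exm}

\subsection{Contractible Runge domains}
The two parts of Theorem~\ref{thmC} are proved separately.

\begin{thm}
There is a contractible Runge domain in $\C^2$ that is not simply connected at infinity.
\end{thm}

\begin{proof}
Let $M$ be the exterior of the trefoil and $H_1=M\times[0,1]$. This is the exterior of a ribbon disc, so it is admissible, with $L_1$ a single circle. The boundary of $H_1$ is the double of~$M$. Its fundamental group $\Gamma_1$ is torsion-free and contains an element $g\ne1$ that is trivial in $\pi_1(H_1)$.

We construct admissible pairs $(H_j,L_j)$ with $L_j$ a single circle, so that the groups $\Gamma_j=\pi_1(H_j-\Int H_1)$ are torsion-free and each injects into the next. Suppose that $(H_j,L_j)$ has been found. Let $\mu\in\pi_1(\p H_j)$ be the class of~$L_j$. As $H_j\cup_{L_j}$ is a ball, $\mu$ normally generates $\pi_1(H_j)$ and generates $H_1(H_j;\Z)\cong\Z$.

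Seen from $\p H_j$, the cobordism $H_j-\Int H_1$ has only handles of index $2$ and~$3$. So $\pi_1(\p H_j)$ maps onto $\Gamma_j$, and we can lift $g$ to an element $g_j\in\pi_1(\p H_j)$. This element is trivial in $\pi_1(H_j)$. Apply (B), creating a $1$-handle $y$ and a circle~$a$. Slide $L_j$ over $a$ twice so that it represents
$$
\mu\cdot y\cdot g_jy^{-1}g_j^{-1},
$$
and apply (A) to it. This defines $H_{j+1}$, with $L_{j+1}=a$.

The new relation kills $\mu$ in $\pi_1(H_{j+1})$, so the map $\pi_1(H_j)\to\pi_1(H_{j+1})$ is trivial. On the other hand,
$$
\Gamma_{j+1}=\langle\,\Gamma_j,\;y\mid ygy^{-1}=\mu^{-1}g\,\rangle .
$$
Here $g\ne1$ by induction, and $\mu^{-1}g\ne1$ because it generates $H_1(H_j;\Z)$. Both elements have infinite order, so $\Gamma_{j+1}$ is an HNN extension of~$\Gamma_j$. It is therefore torsion-free and contains~$\Gamma_j$.

By Theorem~\ref{thmA}, the interior of $\bigcup H_j$ is homeomorphic to a Runge domain. It is simply connected, has the homotopy type of a $2$-complex, and has no second homology, so it is contractible. For every $j$, the loop $g_j\subset\p H_j$ is essential in the complement of $\Int H_1$. Hence the domain is not simply connected at infinity.
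\end{proof}

For the second part, the smooth structure has to be kept under control, so the auxiliary handles of Proposition~\ref{follow} cannot be used. Instead, we grow a tower inside a handle that already has the correct framing.

\begin{lem}
\label{kink}
Let $C$ consist of one Weinstein $2$-handle attached along~$\Lambda$. Then $C\sim D\cup C'$, where $D$ is a kinky handle with one positive double point, attached along $\Lambda$ with the Weinstein framing, and $C'$ is one Weinstein $2$-handle attached along its tip with the correct framing.
\end{lem}

\begin{proof}
In a Darboux ball, take a Legendrian meridian of $\Lambda$ with $\tb=-1$. Its Legendrian Whitehead double has a positive clasp, twisting $-1$, and $\tb=1$. Inserting one positive full twist in its two antiparallel strands adds two negative crossings and no cusps to the front. We obtain a Legendrian knot $K$ with $\tb=-1$ that is the untwisted positive Whitehead double of the meridian. If $\Lambda$ is ignored, $K$ is an unknot, and hence the standard Legendrian unknot~\cite{EF}.

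Create a cancelling pair below the handle along~$\Lambda$. The belt circle of its $2$-handle is a standard Legendrian unknot, and by (W1) we can arrange that it is~$K$. As $\Lambda$ is disjoint from $K$, this $2$-handle can be attached last. Call it~$C'$. The remaining cobordism $D$ is given by the framed circle $\Lambda$ and the dotted circle~$K$. This is the standard diagram of a kinky handle with one positive double point~\cite[Chapter~6]{GS}. The handle $C'$ is attached along the $0$-framed meridian of $K$, which is the tip.
\end{proof}

\begin{thm}
There is a Runge domain in $\C^2$ homeomorphic but not diffeomorphic to~$\R^4$.
\end{thm}

\begin{proof}
The standard ribbon disc of the $(-3,-3,3)$ pretzel knot is a decomposable Lagrangian disc~\cite{Ch}. By Conway, Etnyre, and Tosun~\cite{CET}, such a disc is the cocore of a $2$-handle for a Weinstein structure on the ball homotopic to the standard one. Thus $C_0\sim Z_1\cup C_1$, where $Z_1$ is the exterior of the disc and $C_1$ is one Weinstein handle attached along its $0$-framed meridian.

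Apply Lemma~\ref{kink} to $C_1$, then to the resulting handle $C'$, and so on. By Proposition~\ref{realisation}, we obtain a Runge domain diffeomorphic to the interior of $Z_1$ with a Casson handle attached along the $0$-framed meridian. This Casson handle has a single positive double point at every stage. Bi\v zaca and Gompf~\cite{BG} proved that this manifold is an exotic $\R^4$, see also~\cite[\S 9.3]{GS}.
\end{proof}

\subsection{Asphericity}
Call a finite presentation $2$-complex {\it AC-trivial\/} if its presentation can be reduced to the empty one by Andrews--Curtis moves, including the addition and removal of a generator together with a relator equal to it. Whitehead's asphericity conjecture predicts that all subcomplexes of such complexes are aspherical. This case contains the asphericity problem for ribbon disc complements studied by Howie~\cite{Ho}. The following consequence of Theorem~\ref{thmA} involves only homotopy types and may well be known to experts.

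\begin{cor}
All Runge domains in $\C^2$ are aspherical if and only if all connected subcomplexes of AC-trivial complexes are aspherical.
\end{cor}

\begin{proof}
For an admissible pair $(H,L)$, the spine of $H$ is a subcomplex of the spine of $H\cup_L$, and the latter is AC-trivial. Homotopy groups commute with increasing unions, so the `if' part follows from Proposition~\ref{necessary}.

Conversely, let $P$ be AC-trivial. After adding trivial generators and relators, it can be reached from the empty presentation without removing any. Up to a change of basis of the free group and homotopies of the attaching maps, the moves can then be carried out by operations (B) and~(S). Given a subcomplex $Q\subset P$, apply (A) to the circles corresponding to its relators and to the added trivial relators. The resulting admissible handlebody is homotopy equivalent to the wedge of $Q$ with some circles, and its interior is homeomorphic to a Runge domain. If that domain is aspherical, then so is~$Q$.
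\end{proof}

\end{document}
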